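\documentclass[12pt]{article}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcounter{results}[section]
\renewcommand{\theresults}{\thesection.\arabic{results}}
\theoremstyle{plain}
\newtheorem{theorem}[results]{Theorem}
\newtheorem{lemma}[results]{Lemma}
\newtheorem{corollary}[results]{Corollary}
\newtheorem{remark}[results]{Remark}
\newtheorem{conj}[results]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\D}{\nabla}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\id}{\,\mathrm{d}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
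\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Sharp lower bounds for the index of constant mean curvature surfaces in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp linear lower bound on the Morse index of closed constant mean curvature (CMC) surfaces in terms of a Willmore-type energy, and find the optimal constant in the limit of large index and fixed genus. This settles a conjecture of Seemungal and Sharp, which is true for immersions and false if branch points are allowed. The analytic input is an upper bound for Laplace eigenvalues on surfaces of any genus with the optimal leading term $8\pi k$.
\end{abstract}

\section{Introduction}

In dimension two the number of negative eigenvalues of $-\Delta-q$ is not bounded from above by $\int q$, but it is bounded from below by it. Let $\Si$ be a closed connected Riemann surface of genus $g$. By a \emph{density} on $\Si$ we mean a measure $\mu$ which is a bounded non-negative multiple of a smooth area form. We write $k(\mu)$ for the index of the conformally invariant quadratic form
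$$Q_\mu(f)=\int_\Si|\D f|^2-\int_\Si f^2\id\mu .$$
If $0=\la_0<\la_1\leq\dots$ are the Laplace eigenvalues of a conformal metric and $\mu=\la_k\id\Si$, then $k(\mu)\leq k$. So an upper bound for $\mu(\Si)$ in terms of $k(\mu)$ is an upper bound for $\la_k\Area(\Si)$.

The case $k=1$ is due to J.~Hersch \cite{He} and to P.~Yang and S.-T.~Yau \cite{YY}. N.~Korevaar \cite{Ko} proved that $\la_k\Area(\Si)\leq C(g+1)k$ (see also \cite{GNY}), and A.~Hassannezhad \cite{Ha} improved this to $C(g+k)$. The optimal constant for all $k$ is known on the sphere, where Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} proved that
\begin{equation}\label{eq:KNPP}
\la_k\Area(\Sp^2)\leq 8\pi k\qquad\text{for every smooth metric and every $k\geq1$.}
\end{equation}
Pulling back by a meromorphic function gives the bound $8\pi k\lfloor (g+3)/2\rfloor$ in genus $g$. We will need an estimate in which $k$ and $g$ are added rather than multiplied, and whose constants are under control.

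\begin{theorem}\label{thm:spectral}
Let $\mu\neq0$ be a density on a closed Riemann surface of genus $g$, and let $k=k(\mu)$.
\begin{enumerate}
\item For every integer $m>k$ we have $\displaystyle\mu(\Si)\leq 4\pi\,\frac{m(m+g-1)}{m-k}$.
\item There is a universal $C<\infty$ so that $\mu(\Si)\leq(8\pi+\eps)k+C\eps^{-4}g$ for every $\eps\in(0,1)$.
\end{enumerate}
\end{theorem}

Taking $m=2k$, every metric on $\Si$ satisfies $\la_k\Area(\Si)\leq8\pi(2k+g-1)$. Let $\Lambda_k(g)$ be the supremum of $\la_k\Area$ over all metrics on an orientable surface of genus $g$. Colbois and El Soufi \cite{CE} showed that $\Lambda_k(g)\geq8\pi k$, so the second part is optimal and gives
$$\lim_{k\to\infty}\frac{\Lambda_k(g)}{k}=8\pi\qquad\text{for every $g$.}$$

\subsection{The index of a CMC surface}

\paragraph{Terminology} We follow \cite{SS}. A \emph{branched CMC $h$-immersion} is a branched conformal immersion $u:\Si\to N^3$ of a closed connected Riemann surface into an oriented Riemannian three-manifold, with mean curvature vector $h\nu$ for a constant $h$. Here $h$ is the sum of the principal curvatures. We let $g$ be the genus and $b$ the number of branch points counted with multiplicity, and we call $u$ \emph{unbranched} if $b=0$. The index and nullity of
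$$\int_\Si|\D f|^2-qf^2\id\Si,\qquad q=|A|^2+\Ric_N(\nu,\nu),$$
on $C^\infty(\Si)$ are denoted by $i$ and $n$. The index for volume-preserving variations is $i$ or $i-1$.

\medskip

L.~Seemungal and B.~Sharp \cite[Theorem 1.2]{SS} proved that $i+n\leq C\big((1+h^2)\Area(\Si)+g\big)$ in any closed $N$, extending work of Ejiri and Micallef \cite{EM} on minimal surfaces. They asked for the reverse inequality.

\begin{conj}[Seemungal--Sharp: Conjecture 1.4 in \cite{SS}]\label{conj:SS}
If $N$ has positive sectional curvature, then every branched CMC $h$-immersion satisfies $c\big((1+h^2)\Area(\Si)+g\big)\leq i+n$ with $c=c(N)>0$. In $\R^3$ and in flat three-tori, $c\big(h^2\Area(\Si)+g\big)\leq i+n$.
\end{conj}

We take the curved manifold $N$ to be closed, as in the upper bound. Lower bounds by the genus were known in special ambient spaces, through the method of harmonic one-forms \cite{Ros,ACS,CO}. The closest earlier work is that of R.~Caniato \cite{Ca} on minimal surfaces. He bounds the genus linearly by the index, with a universal constant in positive Ricci curvature. In positive scalar curvature he also bounds the area linearly by $i+1$, with a constant depending on the ambient metric. Our main result allows any $h$, has universal constants, and identifies the optimal ones for the area.

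\begin{theorem}\label{thm:main}
Suppose that $u:\Si\to N^3$ is a branched CMC $h$-immersion, that $\Ric_N\geq2\rho$ for some $\rho\in\R$, and that $\sigma:=h^2+4\rho\geq0$. Then
\begin{align}
\sigma\Area(\Si)&\leq16\pi\, i+4\pi b,\label{eq:A}\\
\sigma\Area(\Si)+2\pi(g-1)&\leq18\pi\, i+4\pi b,\label{eq:B}\\
\sigma\Area(\Si)&\leq(8\pi+\eps)\,i+C\eps^{-4}(g+1)+4\pi b\label{eq:C}
\end{align}
for every $\eps\in(0,1)$, where $C$ is universal. If $b=0$ and $\sigma>0$, then equality holds in \eqref{eq:A} if and only if $\Si$ is a totally umbilic sphere at whose points $\Ric_N=2\rho$.
\end{theorem}

For instance, the Willmore energy $\frac14h^2\Area(\Si)$ of a closed immersed CMC surface in $\R^3$ is at most $4\pi$ times its index, with equality only for round spheres. Since $q\geq0$ under the above hypotheses we have $i+n\geq1$, and \eqref{eq:B} gives the following.

\begin{corollary}\label{cor:conj}
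Under the hypotheses of Theorem \ref{thm:main}, an unbranched $u$ satisfies
$$\sigma\Area(\Si)+2\pi g\leq20\pi(i+n).$$
Hence Conjecture \ref{conj:SS} holds for unbranched immersions. In a closed $N$ of positive Ricci curvature, $i+n$ is then comparable to $(1+h^2)\Area(\Si)+g$, with constants depending only on $N$.
\end{corollary}

\begin{remark}\label{rem:sharp}
The coefficient $8\pi$ in \eqref{eq:C} cannot be lowered, whatever the error term in $g$. This is shown by Delaunay tori with many lobes and small necks in a fixed flat three-torus; see Section \ref{sec:examples}.
\end{remark}

The term in $b$ cannot be removed either. As stated, for branched immersions, Conjecture \ref{conj:SS} fails in both of its terms.

\begin{theorem}\label{thm:branched}
Let $S$ be a round sphere in $\R^3$ or $\Sp^3$ and let $d\geq2$. There are $d$-fold branched covers of $S$, of arbitrarily large genus, which have $i=1$ and $n=3$.
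\end{theorem}

Theorem \ref{thm:main} gives the constant $16\pi$ in every genus, and the constant $8\pi$ when the index is large compared with the genus. We have not been able to close the gap between the two, and pose the following.

\begin{conj}
Every density satisfies $\mu(\Si)\leq8\pi(k(\mu)+g)$. Consequently, in Theorem \ref{thm:main}, $\sigma\Area(\Si)\leq8\pi(i+1)+4\pi b$.
\end{conj}

Finally we turn to ambient spaces with some negative curvature. Let $\mathbb E(\kappa,\tau)$ be the homogeneous three-manifold which fibres over the surface of curvature $\kappa$ with bundle curvature $\tau$. The range $\kappa<4\tau^2$ contains $\mathbb H^2\times\R$, $\mathrm{Nil}_3$, $\widetilde{\mathrm{SL}}_2(\R)$ and the Berger spheres with long fibres. Here the Ricci hypothesis of Theorem \ref{thm:main} is not the right one. At the price of a term in the genus, we can bound the area under the optimal hypothesis.

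\begin{theorem}\label{thm:Ekt}
Suppose that $N$ is locally isometric to $\mathbb E(\kappa,\tau)$ with $\kappa<4\tau^2$, and that $u:\Si\to N$ is an unbranched CMC $h$-immersion with $\delta:=h^2+\kappa>0$. Then
$$\delta\Area(\Si)\leq16\pi\,(1+t_0\arctan t_0)^2\,(2i+g-1),\qquad t_0^2=\frac{4\tau^2-\kappa}{\delta}.$$
\end{theorem}

If $\delta<0$ there is no such bound. In the product of a closed hyperbolic surface with a circle, the tori over closed curves of constant geodesic curvature $|h|<1$ have $q=\delta$, so all their finite covers are stable. Theorem \ref{thm:Ekt} is a quantitative counterpart of the result of Manzano, P\'erez and Rodr\'iguez \cite{MPR} that no complete parabolic stable CMC surface exists when $\delta>0$.

\section{Holomorphic test functions}

Here we prove the first part of Theorem \ref{thm:spectral}. The test functions are the entries of the projector of a balanced holomorphic map to $\mathbb{CP}^{m-1}$. They go back to Bourguignon, Li and Yau \cite{BLY}, and have been used for $\la_1$ on surfaces in \cite{Ros2,KV} and for higher eigenvalues in \cite{Kok}. We do not try to make them orthogonal to the low eigenfunctions. Instead we use that each eigenfunction carries at most a fraction $1/m$ of their norm. This is the statement that the Berezin transform is a Markov operator, for which see \cite{IKPS}.

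Let $s_1,\dots,s_m$, with $m\geq2$, be linearly independent holomorphic sections of a line bundle of degree $d$ over $\Si$. After dividing by their common zeros they define a holomorphic map $[s]:\Si\to\mathbb{CP}^{m-1}$ of degree $d'\leq d$, whose image lies in no hyperplane. Let $P=ss^*/|s|^2$ be the orthogonal projector onto $[s]$. We give Hermitian matrices the norm $|X|^2=\tr X^2$, so that $|P|=1$. In a local coordinate $z=x+\sqrt{-1}\,y$, with $\perp$ the projection orthogonal to $s$,
$$|P_x|^2+|P_y|^2=4\frac{|s_z^\perp|^2}{|s|^2}=(\partial_x^2+\partial_y^2)\log|s|^2 ,$$
and therefore
\begin{equation}\label{eq:energy}
\int_\Si|\D P|^2=4\pi d'.
\end{equation}
Given a density $\mu\neq0$, we may replace the $s_j$ by another basis of their span so that
\begin{equation}\label{eq:balanced}
\int_\Si P\id\mu=\frac{\mu(\Si)}{m}\,I .
\end{equation}
This is the balancing lemma of \cite{BLY}; a proof is given in Appendix \ref{app}.

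\begin{lemma}\label{lem:berezin}
If \eqref{eq:balanced} holds, then every real $f\in L^2(\mu)$ satisfies
$$\Big|\int_\Si fP\id\mu\Big|^2\leq\frac{\mu(\Si)}{m}\int_\Si f^2\id\mu .$$
\end{lemma}

\begin{proof}
The kernel $B(x,y)=\tr\big(P(x)P(y)\big)$ is symmetric and non-negative. By \eqref{eq:balanced} we have $\int B(x,y)\id\mu(y)=\mu(\Si)/m$ for every $x$. Hence
$$\Big|\int_\Si fP\id\mu\Big|^2=\iint f(x)f(y)B(x,y)\id\mu\id\mu\leq\iint\frac{f(x)^2+f(y)^2}{2}B(x,y)\id\mu\id\mu ,$$
which is the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectral}, part 1]
Since $\mu\neq0$, the quantity $\int|\D f|^2+\int f^2\id\mu$ is the square of an equivalent norm on $W^{1,2}(\Si)$, and the form $\int f^2\id\mu$ is compact with respect to it. The spectral theorem gives $L^2(\mu)$-orthonormal functions $f_0,\dots,f_{k-1}$ which weakly solve $-\Delta f_j=\la_jf_j\,\mu$. Here $f_0$ is constant, the eigenvalues $0=\la_0<\la_1\leq\dots\leq\la_{k-1}$ are less than $1$, and $Q_\mu\geq0$ on the $L^2(\mu)$-orthogonal complement of the $f_j$. Thus for all $f\in W^{1,2}(\Si)$,
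\begin{equation}\label{eq:spec}
\int_\Si|\D f|^2\geq\int_\Si f^2\id\mu-\sum_{j=0}^{k-1}(1-\la_j)\Big(\int_\Si ff_j\id\mu\Big)^2 .
\end{equation}

Let $m>k\geq1$. By Riemann--Roch, a line bundle of degree $d=m+g-1$ has at least $m$ independent holomorphic sections. Choose $m$ of them so that \eqref{eq:balanced} holds. Apply \eqref{eq:spec} to the components of $P$ in an orthonormal basis of the Hermitian matrices, and sum. By \eqref{eq:energy} and Lemma \ref{lem:berezin},
\begin{equation}\label{eq:chain}
4\pi(m+g-1)\geq\int_\Si|\D P|^2\geq\mu(\Si)-\frac{\mu(\Si)}{m}\sum_{j=0}^{k-1}(1-\la_j)\geq\mu(\Si)\Big(1-\frac km\Big).
\end{equation}
This is the desired inequality.
\end{proof}

\begin{remark}\label{rem:equality}
Suppose that equality holds with $m=2k$, and that $\mu$ is a smooth positive area form. Then $k=1$ and $g=0$. Indeed, the last inequality in \eqref{eq:chain} is strict if $k\geq2$, because $\la_1>0$. So $k=1$ and $m=2$. Equality in the first step says that $[s]$, viewed as a map $\phi:\Si\to\Sp^2\subset\R^3$, has degree $g+1$. Equality in the second says that $Q_\mu$ vanishes on the components of $\phi$. These are orthogonal to $f_0$, so they solve $-\Delta\phi=\phi\,\mu$. Since $|\phi|=1$ we get $\mu=|\D\phi|^2\id\Si$. Hence $\phi$ has no branch points, and its degree is one.
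\end{remark}

\section{Comparison with the sphere}

To prove the second part of Theorem \ref{thm:spectral} we cut $\Si$ into planar pieces, apply \eqref{eq:KNPP} to each, and check that the cutting costs only $O(g)$ negative directions. We use \eqref{eq:KNPP} in the form
\begin{equation}\label{eq:sphere}
\mu(\Sp^2)\leq8\pi\,k(\mu)\qquad\text{for every density $\mu$ on $\Sp^2$,}
\end{equation}
which follows from it by approximation (see Appendix \ref{app}). This is already the theorem when $g=0$. In this section $C$ denotes a universal constant which may change from line to line.

\begin{lemma}\label{lem:cut}
Let $g\geq1$, let $\mu$ be a density on $\Si$, and let $0<\eta<\frac1{100}$. There are finitely many open sets $\Om_\al\subset\Si$, each conformally a subset of $\Sp^2$, Lipschitz functions $\chi_\al:\Si\to[0,1]$ compactly supported in $\Om_\al$, and linear subspaces $Z_\al\subset C^\infty(\Om_\al)$, such that:
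\begin{enumerate}[(a)]
\item the sets $\{\chi_\al>0\}$ are pairwise disjoint, and $\sum_\al\mu(\{\chi_\al=1\})\geq(1-C\eta)\mu(\Si)$;
\item $\sum_\al\codim Z_\al\leq C\eta^{-4}g$;
\item $\int f^2|\D\chi_\al|^2\leq\eta^2\int_{\Om_\al}|\D f|^2$ for every $f\in Z_\al$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove one point from $\Si$ and give the rest its complete conformal hyperbolic metric, of area $2\pi(2g-1)$. All distances below refer to this metric. The injectivity radius $\inj$ is $1$-Lipschitz, and we set it equal to zero at the puncture. By the collar lemma \cite[Theorems 4.1.6 and 4.4.6]{Bu}, the set $\{\inj<\frac12\}$ has finitely many components. One is a disc about the puncture and the others are annuli.

\paragraph{The net} Let $r=\frac1{100}$, and let $p_1,\dots,p_J$ be a maximal $r$-separated subset of $T=\{\inj\geq\frac14\}$. The balls $B_j=B(p_j,r)$ cover $T$, and the balls $B(p_j,5r)$ are embedded discs. The balls $B(p_j,r/2)$ are disjoint, so comparing areas gives $J\leq Cg$. For the same reason each point lies in at most $M$ of the balls $B(p_j,5r)$, where $M$ is universal.

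\paragraph{The cut-off functions} Put $d_0=\inj$, and $d_j=\mathrm{dist}(\cdot,p_j)$ for $1\leq j\leq J$. By averaging we can choose $t_0\in[\frac3{10},\frac4{10}]$ and $t_j\in[r,2r]$ so that the shells $S_j=\{|d_j-t_j|\leq\eta\}$ satisfy
$$\mu(S_0)\leq20\eta\,\mu(\Si),\qquad\mu(S_j)\leq\frac{2\eta}{r}\,\mu\big(B(p_j,3r)\big)\quad\text{for $j\geq1$.}$$
Thus $\sum_j\mu(S_j)\leq C\eta\,\mu(\Si)$. For $0\leq j\leq J$ define
$$\psi_j=\min\big\{t_j-d_j,\ d_0-t_0,\ \dots,\ d_{j-1}-t_{j-1}\big\},\qquad\chi_j=\min\{1,\psi_j^+/\eta\}.$$
The sets $\{\chi_j>0\}$ are disjoint, and $|\D\chi_j|\leq1/\eta$. Every point $x$ has $d_j(x)<t_j$ for some $j$: either $\inj(x)<t_0$, or $x\in T$ and so $x$ lies in some $B_j$. If $x$ is in none of the shells, then $\chi_j(x)=1$ for the first such $j$.

For $j\geq1$ we take $\Om_j=B(p_j,5r)$. We split $\chi_0$ into its restrictions to the components of $\{\inj<\frac12\}$, and take these components as the remaining sets $\Om_\al$. This proves (a).

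\paragraph{The subspaces} Let $E_\al$ be the support of $\D\chi_\al$. In all cases $E_\al\subset\{\inj\geq t_0-\eta\}\subset T$, so $E_\al$ is covered by those balls $B_l$ which meet it. Each such $B_l$ lies in $\Om_\al$. Indeed, for the pieces of $\chi_0$ we have $\inj\leq\frac4{10}+2r<\frac12$ on $B_l$, and for $j\geq1$ we have $B_l\subset B(p_j,4r)$. It follows that a given $B_l$ meets at most $M+1$ of the sets $E_\al$.

The balls $B_l$ are all isometric to one hyperbolic disc. By Weyl's law this disc has at most $C\eta^{-4}$ Neumann eigenvalues below $\Lambda=M\eta^{-4}$. Let $Z_\al$ consist of the functions which, on each $B_l$ meeting $E_\al$, are orthogonal to the corresponding eigenfunctions. Then $\sum_\al\codim Z_\al\leq(M+1)J\cdot C\eta^{-4}$, which is (b). For $f\in Z_\al$, summing over the balls which meet $E_\al$,
$$\int f^2|\D\chi_\al|^2\leq\frac1{\eta^2}\sum_l\int_{B_l}f^2\leq\frac{1}{\eta^2\Lambda}\sum_l\int_{B_l}|\D f|^2\leq\eta^2\int_{\Om_\al}|\D f|^2 .$$
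Both ends of this inequality are conformally invariant, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectral}, part 2]
We may assume $g\geq1$. Apply Lemma \ref{lem:cut} and regard each $\Om_\al$ as a subset of $\Sp^2$. The restriction $\mu_\al$ of $\mu$ to the compact set $\{\chi_\al=1\}$ is then a density on $\Sp^2$. By \eqref{eq:sphere}, applied to $(1+\eta)^{-2}\mu_\al$, there is a subspace $F_\al\subset C^\infty(\Sp^2)$ with
$$\dim F_\al\geq\frac{\mu_\al(\Sp^2)}{8\pi(1+\eta)^2}\qquad\text{and}\qquad(1+\eta)^2\int_{\Sp^2}|\D f|^2<\int f^2\id\mu_\al\quad\text{for $0\neq f\in F_\al$.}$$
Suppose that $0\neq f\in F_\al$ and $f|_{\Om_\al}\in Z_\al$. By (c) and the triangle inequality in $L^2$,
$$\int_\Si|\D(\chi_\al f)|^2\leq(1+\eta)^2\int_{\Om_\al}|\D f|^2<\int f^2\id\mu_\al\leq\int_\Si(\chi_\al f)^2\id\mu .$$
So $Q_\mu(\chi_\al f)<0$, and in particular $\chi_\al f\neq0$. By (a), functions coming from different $\al$ are $Q_\mu$-orthogonal. Using (a) and (b) we conclude that
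$$k\geq\sum_\al\big(\dim F_\al-\codim Z_\al\big)\geq\frac{1-C\eta}{8\pi(1+\eta)^2}\,\mu(\Si)-C\eta^{-4}g .$$
The theorem follows on taking $\eta$ to be a small universal multiple of $\eps$.
\end{proof}

\section{The CMC index bounds: proofs of the main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first recall the behaviour at a branch point. In a local coordinate $z$, the CMC equation takes the form $\D_{\partial_{\bar z}}u_z=\mathcal Bu_z$ for a smooth endomorphism $\mathcal B$. So $u_z$ is a holomorphic section for some holomorphic structure on $u^*TN\otimes\C$. At a branch point of order $l$ it is therefore $z^l$ times a smooth non-vanishing section. Hence $\nu$ extends smoothly, $q\id\Si$ is a smooth two-form, and the Gauss--Bonnet formula reads
$$\int_\Si K\id\Si=2\pi(2-2g+b).$$

Let $e_1,e_2$ be an orthonormal tangent frame and let $\mathring A$ be the trace-free part of $A$. The definition of $q$ and the Gauss equation give, respectively,
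\begin{align}
q&=|\mathring A|^2+\tfrac12h^2+\Ric_N(\nu,\nu)\ \geq\ |\mathring A|^2+\tfrac12\sigma,\label{eq:q1}\\
q&=h^2-2K+\Ric_N(e_1,e_1)+\Ric_N(e_2,e_2)\ \geq\ \sigma-2K.\label{eq:q2}
\end{align}
By \eqref{eq:q1}, $\mu=q\id\Si$ is a density, and $k(\mu)=i$. Integrating \eqref{eq:q2},
\begin{equation}\label{eq:mass}
\sigma\Area(\Si)+8\pi(g-1)\leq\mu(\Si)+4\pi b .
\end{equation}
If $\mu=0$ then $\sigma=0$ by \eqref{eq:q1}, and the three inequalities follow at once from \eqref{eq:mass}. Otherwise $i\geq1$, and the first part of Theorem \ref{thm:spectral}, with $m=2i$ and with $m=3i$, gives
$$\mu(\Si)\leq16\pi i+8\pi(g-1)\qquad\text{and}\qquad\mu(\Si)\leq18\pi i+6\pi(g-1).$$
Inserting these in \eqref{eq:mass} we obtain \eqref{eq:A} and \eqref{eq:B}. The second part of Theorem \ref{thm:spectral} gives \eqref{eq:C} in the same way.

Now let $b=0$ and $\sigma>0$, and suppose that equality holds in \eqref{eq:A}. Then $\mu$ is smooth and positive, and Remark \ref{rem:equality} gives $i=1$ and $g=0$. So $\sigma\Area(\Si)=16\pi$ and $\int q\id\Si=8\pi=\frac12\sigma\Area(\Si)$. By \eqref{eq:q1}, $\mathring A\equiv0$ and $\Ric_N(\nu,\nu)\equiv2\rho$. Equality also holds in \eqref{eq:q2}, so $\Ric_N(e_j,e_j)\equiv2\rho$ for $j=1,2$. As $\Ric_N\geq2\rho$, this means that $\Ric_N=2\rho$ at the points of $\Si$.

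Conversely, under these conditions $q=\sigma/2$ and $K=\sigma/4$. Then $\Si$ is a round sphere of area $16\pi/\sigma$ whose first non-zero eigenvalue is $q$, and so $i=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ekt}]
Let $\xi$ be the unit vertical Killing field, which is defined locally up to sign. Write $v=\langle\xi,\nu\rangle$ and $\xi=T+v\nu$. Let $\pm\beta$ be the eigenvalues of $\mathring A$, with $\beta\geq0$, and set
$$a^2=\tfrac14h^2+\tau^2,\qquad\ell=4\tau^2-\kappa>0,\qquad y=\ell(1-v^2),\qquad D=4a^2-y=\delta+\ell v^2 .$$
We have $\Ric_N(\nu,\nu)=2\tau^2-y$ and $|T|^2=1-v^2$. The structure equations \cite{Da} give $\D v=-(\frac h2+\tau J+\mathring A)T$, where $J$ is rotation through a right angle. Also $v$ is a Jacobi field. Therefore
$$q=2a^2+2\beta^2-y,\qquad\ell|\D v|^2\geq y(a-\beta)^2,\qquad\Delta v=-qv .$$

Consider the function
$$w=1+t\arctan t,\qquad t=v\sqrt{\ell/\delta}.$$
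It was used by Torralbo and Urbano \cite{TU} in their study of CMC spheres; see \cite{EsM} for recent work on stability in $\mathrm{Nil}_3$. It is even in $v$, hence globally defined, and $1\leq w\leq W:=1+t_0\arctan t_0$. As a function of $v$ it satisfies $w''=2\ell\delta/D^2$ and $w-vw'=\delta/D$. Thus on any CMC $h$-surface,
\begin{align*}
(\Delta+q)w&=\frac{\delta}{D^2}\big(2\ell|\D v|^2+Dq\big)\\
&\geq\frac{\delta}{D^2}\Big(2y(a-\beta)^2+(4a^2-y)(2a^2+2\beta^2-y)\Big)\\
&=\frac{\delta}{2D^2}\Big((4a\beta-y)^2+D^2\Big)\ \geq\ \frac\delta2 .
\end{align*}
For every $f\in C^\infty(\Si)$, integration by parts now gives
$$\int_\Si|\D(wf)|^2-q(wf)^2=\int_\Si w^2|\D f|^2-f^2w(\Delta+q)w\leq W^2Q_\mu(f),\qquad\mu=\frac{\delta}{2W^2}\id\Si .$$
So $k(\mu)\leq i$, and Theorem \ref{thm:spectral} with $m=2k(\mu)$ gives $\mu(\Si)\leq8\pi(2i+g-1)$.
\end{proof}

\subsection{Proofs of Remark \ref{rem:sharp} and Theorem \ref{thm:branched}}\label{sec:examples}

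\begin{proof}[Proof of Remark \ref{rem:sharp}]
As the neck of an unduloid shrinks, one period converges to a round sphere, and the scale-invariant quantity $h^2\Area$ of one period tends to $16\pi$. Given $\eps>0$, fix an unduloid for which it exceeds $16\pi-\eps$. For large $l$, rescale it so that $l$ periods have length one. We obtain an embedded CMC torus in $\R^3/\Z^3$ with $h^2\Area>(16\pi-\eps)l$.

We claim that $i\leq2l$. Separate variables in the angle of rotation. The radial component of the outer unit normal is a positive solution of the Jacobi equation in the first Fourier mode. So this mode, and hence every higher one, contributes nothing to the index. In the rotationally invariant mode, the axial component of the normal solves a periodic Sturm--Liouville equation and has exactly $2l$ zeros. By Sturm's oscillation theorem this mode has at most $2l$ negative eigenvalues.

Thus $h^2\Area>(8\pi-\eps/2)\,i$ along a sequence of tori with $h^2\Area\to\infty$.
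\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branched}]
After rescaling, the second variation of $S$ is $\int|\D f|^2-2f^2$ on the unit sphere $\Sp^2$, and that of a branched cover is its pull-back. Let $\eta>0$ be small, and let $p_1,\dots,p_J$ be a maximal $\eta$-separated subset of $\Sp^2$. The discs $D_j=B(p_j,\eta/3)$ are disjoint, and the discs $B(p_j,\eta)$ cover $\Sp^2$ with bounded overlap. Choose a stereographic coordinate $z$ whose pole lies outside the closures of the $D_j$. Let $\Si\to\Sp^2$ be the compact Riemann surface of
$$\zeta^d=\prod_{j=1}^J\big(z-z(p_j)\big).$$
It is totally ramified over each $p_j$, so it is connected, and its genus tends to infinity as $\eta\to0$.

The space $W^{1,2}(\Si)$ is the direct sum of the functions pulled back from $\Sp^2$ and the functions whose sum over each fibre is zero. The two summands are orthogonal for the second variation, and the first has index one and nullity three. We show that the second variation is positive definite on the second summand if $\eta$ is small.

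Let $f$ have zero sum over the fibres. Define $F\geq0$ on $\Sp^2$ by letting $F^2$ be the sum of $f^2$ over the fibre. Then $\int_{\Sp^2}F^2=\int_\Si f^2$ and $\int_{\Sp^2}|\D F|^2\leq\int_\Si|\D f|^2$. The preimage of a circle of radius less than $\eta/3$ about $p_j$ is a single circle, of length at most $2\pi d\eta$, on which $f$ has mean zero. Wirtinger's inequality on these circles gives
$$\sum_j\int_{D_j}F^2\leq d^2\eta^2\int_\Si|\D f|^2 .$$
On the other hand, the Poincar\'e inequality gives
$$\int_{B(p_j,\eta)}F^2\leq C\int_{D_j}F^2+C\eta^2\int_{B(p_j,\eta)}|\D F|^2 .$$
Summing over $j$, we find $\int_\Si f^2\leq Cd^2\eta^2\int_\Si|\D f|^2$. It remains to take $\eta$ so small that $2Cd^2\eta^2<1$.
\end{proof}

\appendix
\section{Balancing and approximation}\label{app}

We prove the two standard facts used above.

\begin{proof}[Proof of \eqref{eq:balanced}]
For a positive definite Hermitian matrix $G$ with $\det G=1$, set
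$$\mathcal F(G)=\int_\Si\log\tr(GP)\id\mu .$$
For a unit vector $e\in\C^m$ let $U_e=\log\langle Pe,e\rangle\leq0$. Since $[s]$ lies in no hyperplane, compactness of the unit sphere gives $\max_\Si U_e\geq-C$. By the Poincar\'e--Lelong formula, $\Delta U_e\geq-C$ with respect to a fixed smooth metric. Here $C$ depends on $s$ but not on $e$. Green's formula then bounds the average of $U_e$ from below, so that $\int U_e\id\mu\geq-C$ for all $e$.

Taking $e$ to be a top eigenvector of $G$ we get $\mathcal F(G)\geq\mu(\Si)\log\|G\|-C$. Hence $\mathcal F$ attains its minimum at some $G_0$. After replacing $s$ by $G_0^{1/2}s$, the minimum is attained at $I$. Differentiating $\mathcal F(e^{tX})$ at $t=0$ gives $\int\tr(XP)\id\mu=0$ for every trace-free Hermitian $X$. As $\tr P=1$, this is \eqref{eq:balanced}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sphere}]
We may assume $\mu\neq0$, so that $k=k(\mu)\geq1$. Choose smooth positive area forms $\mu_j$ converging to $\mu$ in $L^2$. By the embedding $W^{1,2}\subset L^4$ there are $\eta_j\to0$ with
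$$\Big|\int f^2\id\mu_j-\int f^2\id\mu\Big|\leq\eta_j\Big(\int|\D f|^2+\int f^2\id\mu\Big)\qquad\text{for all $f\in W^{1,2}(\Sp^2)$.}$$
There is a subspace of codimension $k$ on which $Q_\mu\geq0$. On it we have $\int f^2\id\mu_j\leq(1+2\eta_j)\int|\D f|^2$. So the conformal metric with area form $\mu_j$ has $\la_k\geq(1+2\eta_j)^{-1}$, and \eqref{eq:KNPP} gives $\mu_j(\Sp^2)\leq8\pi k(1+2\eta_j)$. Now let $j\to\infty$.
\end{proof}

\end{document}
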